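\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\Uh}{\widehat{U}}
\newcommand{\Ua}{U_{\rm ap}}
\newcommand{\Sy}{\mathbf{S}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dm}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Res}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\renewcommand{\le}{\leqslant}
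\renewcommand{\ge}{\geqslant}

\begin{document}

\title{On the global stability of multi-dimensional rarefaction waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that planar rarefaction waves of arbitrary strength are nonlinearly stable \emph{for all time} in the expansion region. The result holds for the compressible Euler equations with vorticity and entropy in every dimension $d\ge2$, and for a general class of symmetrizable hyperbolic systems. Small perturbations of a smooth wave decay at the almost optimal rate $t^{-1+\delta}$. A centered wave, issuing from a discontinuity, persists as long as its leading front stays flat on the scale $1/t$. Under localized perturbations of size $\eps$ its lifespan is at least of order $1/\eps$, and this order is sharp. After crossing a transient disturbance, it is global if and only if its front comes out flat.
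\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Majda's monograph \cite{Majda} closes with a list of open problems, and the first of them has two halves. One is to construct rarefaction fronts in several space dimensions. The other is to find out how they differ from their one-dimensional counterparts. The first half has been answered on bounded time intervals by Alinhac \cite{Al1,Al2} and, with sharper estimates, by Luo and Yu \cite{LY1,LY2}. For a short time a multi-dimensional fan stays close to a family of one-dimensional fans, so the differences should be sought at large times. These are the subject of this paper.

Our model is the Euler system for a polytropic gas in dimension $d\ge2$,
\begin{equation}\label{Euler}
\pa_t\rho+\nabla\cdot(\rho v)=0,\qquad \rho(\pa_t+v\cdot\nabla)v+\nabla p=0,\qquad (\pa_t+v\cdot\nabla)\varsigma=0 .
\end{equation}
Here $\varsigma$ is the entropy, $p=e^{\varsigma}\rho^\gamma$ with $\gamma>1$, and the sound speed is $c=\sqrt{\gamma p/\rho}$. We write the space variables as $(x,y)\in\R\times\Y$, where $\Y=\T^{d-1}$ or $\R^{d-1}$. The unperturbed wave travels in the $x$ direction. Our aim is to decide whether such a wave survives perturbations without symmetry for all time, and to identify what destroys it when it does not.

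\subsection{Review of the one-dimensional picture}

In a forward-facing simple wave, the speed $\lambda=v^1+c$ solves $\pa_t\lambda+\lambda\pa_x\lambda=0$. If $\lambda(0,\cdot)$ is nondecreasing, we have a \emph{rarefaction wave}. It exists globally and approaches the \emph{centered} wave $\lambda=x/t$, see \cite{CF}. Along a characteristic, $k=\pa_x\lambda$ obeys $\dot k=-k^2$. Thus the expansion erases a perturbation of the profile at the rate $1/t$. The jump of the gradient across the leading edge of a centered wave decays in the same way.

The expansion protects only the region where it takes place. Waves of the other families cross the fan, enter the state behind it, and in general break there \cite{John}. A compression placed in a constant state ahead of the fan breaks as well. For classical inviscid flows, global stability is therefore a statement about the fan and the region ahead of it. Since $\lambda$ is the fastest speed, this region is not influenced from behind. It is also the region considered in \cite{LY1}.

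\subsection{Prior results on multi-dimensional rarefaction waves}

Alinhac \cite{Al1,Al2} proved local existence and uniqueness of centered waves for general systems by a Nash--Moser scheme. Luo and Yu \cite{LY1,LY2} treated the two-dimensional irrotational isentropic equations on $\R\times\T$. They obtained energy estimates without loss of derivatives, and the stability of the Riemann solution with two rarefaction waves, for $0<t\le1$. Jia and Luo added vorticity, shocks and vortex sheets \cite{JL1}, and vacuum for certain exponents \cite{JL2}. All these constructions hold on a fixed bounded time interval.

For large times, relative entropy gives $L^2$ stability of planar waves among entropy solutions \cite{CC,FK}, but it gives neither existence nor regularity. Asymptotic stability of planar waves is known for viscous flows, see for instance \cite{LW,DHLX}. Global inviscid solutions have been obtained from expansion in all directions \cite{Serre,Grassin}, and near outgoing spherical fronts. Of the latter type are the exterior solutions of Q.~Wang \cite{Wang} and the spherically symmetric centered waves of Zhang \cite{Zhang}. For radial rarefactive flows, El-Katri \cite{EK} proved stability without symmetry up to times of order a power of $\log(1/\eps)$. For \emph{compressive} plane simple waves, stability up to shock formation was proved in \cite{SHLW}. Ripples on the edges of a planar centered wave were studied at the linear level in \cite{VP}. We know of no earlier global-in-time result on the regularity of planar rarefaction waves of \eqref{Euler} under multi-dimensional perturbations.

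\subsection{A rough version of the main results}

The precise statements are Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}.

\begin{MainTheorem}
Consider a planar rarefaction wave of \eqref{Euler} of any strength which does not reach vacuum. Let $0<\delta<\frac12$.
\begin{enumerate}
\item[(A)] Suppose that the wave is smooth and strictly expansive on an interval $[x_*,x^*]$. Then every small Sobolev perturbation of the data that vanishes for $x\ge x^*$ gives a solution which is smooth for all $t\ge0$ ahead of the characteristic issuing from $x_*$. There the perturbation decays like $t^{-1+\delta}$.
\item[(B)] Suppose that the wave is centered and $\Y=\T^{d-1}$. The perturbed fan exists from the initial discontinuity up to any time $T\le\infty$ until which the slope of the leading front is a small multiple of $(1+t)^{-1}$, and the state on the front obeys the corresponding bounds. The estimates are independent of $T$.
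\item[(C)] For localized perturbations of size $\eps$, the centered wave exists up to a time of order $1/\eps$, and this order is optimal. If the state ahead becomes constant after a finite time, then the wave is global if and only if its front is flat at that time.
\end{enumerate}
\end{MainTheorem}

\begin{remark}[Generality]
The perturbations may carry vorticity and entropy. Apart from symmetrizability, we use only that the fastest wave is simple, is genuinely nonlinear, and has a curved characteristic cone. The theorems are stated for all such systems.
\end{remark}

\begin{remark}[The data in (A)]
For a profile of $\tanh$ type, (A) applies to all sufficiently small perturbations with support in a given compact set, and to any sector that stops short of the trailing speed. For an affine profile, it applies to a centered wave perturbed in its interior at a positive time. The rate is optimal up to $\delta$, since a change of the one-dimensional profile decays exactly like $1/t$.
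\end{remark}

\begin{remark}[The difference from one dimension]
A one-dimensional fan survives every weak transient disturbance. By (C), a multi-dimensional fan does not, even though it expands everywhere. The instability comes from the corner at the leading edge. By (A), it is absent when the corner is smoothed out and the perturbation starts within the expansion.
\end{remark}

We make no assertion about the region behind the fan, or about the flow after the front has focused.

\subsection{Comments on the proof: difficulties and ideas}

The gradient of the background has size $1/t$, which is not integrable. The usual energy inequality therefore allows polynomial growth, and this is far from enough to control the nonlinear terms. We use the variables $\tau=\log t$ and $u=-x/t$, with the leading front at $u=0$. The perturbation splits into the component $w$ along the fastest eigenvector and the remaining components $q$.

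\smallskip\noindent 1) \emph{Damping.} The expansion damps $w$ at rate $1$ in $\tau$. The components $q$ are swept across the fan, and a weight $e^{-Ku}$ turns this into a damping of size $K$. The weight plays the role of the characteristic flux in the Gronwall lemma of \cite{LY1}.

\smallskip\noindent 2) \emph{Transverse derivatives.} They enter the equations as $t\nabla_y$, and the factor $t$ cancels the damping of $w$. However, the curvature of the cone allows us to solve the equation for $q$ algebraically for $t\nabla_yw$. This expresses it through derivatives of $q$, which are strongly damped. The mechanism is the coupling of Shizuta and Kawashima \cite{SK}, with transport in the place of dissipation.

\smallskip\noindent 3) \emph{The leading front.} On the front of a centered wave, the dependence on $y$ does not disperse, and high normal derivatives grow. This takes place in a layer $u\lesssim t^{-2}$, with the diffractive scaling of \cite{ZK}. We use weights built from $\Lambda\approx(1+t^2u)^{1/2}$. Their exponent must be small enough to preserve damping, and large enough for the Sobolev inequality to control the gradient. This leaves the window $0<\delta<\frac12$. In that window, some derivatives produce terms of the wrong sign. The relation in 2) trades each of these terms for another derivative, and we order the derivatives so that the resulting inequalities are triangular.

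\smallskip\noindent 4) \emph{One estimate for all times.} We straighten only the leading front, and do not use a characteristic foliation. As in \cite{Al1,LY2}, we subtract an approximate solution. Here its first normal derivative on the front is enough, and a single estimate covers $-\infty<\tau<\infty$.

\subsection{Organization of the paper}
Section \ref{sec2} contains the assumptions and the linearized operator. In Section \ref{sec3} we state the theorems, define the energies, and state the a priori estimate. That estimate is proved in Sections \ref{sec4}--\ref{sec6}. The three theorems are proved in Sections \ref{sec7}, \ref{sec8} and \ref{sec9}. We use without proof only the classical local theory of smooth solutions of symmetric hyperbolic systems \cite[Chapter 2]{Majda}. Namely, for integers $N>\frac d2+1$, we use existence for a time controlled by the $H^N$ norm, persistence of smoothness, stability, and finite speed of propagation.

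\section{Rarefaction waves in self-similar coordinates}\label{sec2}

\subsection{The structural assumptions}
We consider a system with smooth coefficients
\begin{equation}\label{system}
\pa_tU+A^1(U)\pa_xU+A^a(U)\pa_aU=0,\qquad U\in\R^n .
\end{equation}
The index $a$ is summed over $2,\dots,d$, and $\pa_a=\pa/\pa y^a$. We assume that there is a smooth positive definite symmetric matrix $S(U)$ such that all $SA^j$ are symmetric. Let $\lambda(U,\omega)$ be the largest eigenvalue of $A(U,\omega)=\sum_j\omega_jA^j(U)$. We fix a compact arc $\mathscr C$ of states with the following properties.
\begin{itemize}
\item[$\mathbf{(H_1)}$] On $\mathscr C$, the eigenvalue $\lambda(U,e_1)$ is simple and genuinely nonlinear, and $\mathscr C$ is an integral curve of its eigenvector.
\item[$\mathbf{(H_2)}$] On $\mathscr C$, the Hessian of $\lambda(U,\omega)$ in $(\omega_2,\dots,\omega_d)$ is positive definite at $\omega=e_1$.
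\end{itemize}
For $(U,\omega)$ near $\mathscr C\times\{e_1\}$, let $r$ and $\ell$ be the right and left eigenvectors with $d_U\lambda\cdot r=1$ and $\ell r=1$.

The Euler system in the unknowns $(p,v,\varsigma)$ has the symmetrizer ${\rm diag}((\rho c^2)^{-1},\rho I,1)$, and $\lambda=v\cdot\omega+c|\omega|$. The Hessian in $\mathbf{(H_2)}$ is $cI$. Hence the assumptions hold on every compact arc of a rarefaction curve away from vacuum.

Fix $U_+\in\mathscr C$, and put $r_+=r(U_+,e_1)$, $\ell_+=\ell(U_+,e_1)$ and $\Pi=I-r_+\ell_+$. After a change of frame $A^j\mapsto A^j-c^jI$ with constants $c^j$, we have $\pa_\omega\lambda(U_+,e_1)=0$. By homogeneity $\lambda(U_+,e_1)=0$ as well, so that
\begin{equation}\label{normal}
A^1(U_+)r_+=0,\qquad \ell_+A^1(U_+)=0,\qquad \ell_+A^a(U_+)r_+=0 .
\end{equation}
We define $\Ub(u)$ by $\Ub'=-r(\Ub,e_1)$ and $\Ub(0)=U_+$. Then $\lambda(\Ub(u),e_1)=-u$, and the planar centered wave is $\Ub(-x/t)$. After rescaling time, the part of $\mathscr C$ under consideration is $0\le u\le1$. We fix $u^*\in(0,1)$. The arc can be prolonged slightly, so these normalizations do not restrict the strength of the wave.

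\subsection{Coordinates and frames}
We use coordinates $(\tau,u,y)$ given by $t=e^\tau$ and $x=\phi(t,u,y)$, where $J=-t^{-1}\pa_u\phi>0$. With $\nu_\phi=(1,-\nabla_y\phi)$, the system \eqref{system} becomes
\begin{equation}\label{selfsim}
\Res[U]:=\pa_\tau U+M\pa_uU+tA^a(U)\pa_aU=0,\qquad M=J^{-1}\big(\pa_t\phi-A(U,\nu_\phi)\big).
\end{equation}
The set $\mathscr C\times\{e_1\}$ has a contractible neighborhood. On it we choose a smooth matrix $E(U,\omega)$ with $E^TSE=I$ whose first column is a positive multiple of $r$. Then $E^{-1}A(U,\omega)E$ is symmetric and block diagonal, and the first row of $E^{-1}$ is a multiple of $\ell$. We split vectors accordingly as $V=(w,q)\in\R\times\R^{n-1}$.

Given an approximate solution $\Ua$, we set $E=E(\Ua,\nu_\phi)$ and $U=\Ua+EV$. Multiplying \eqref{selfsim} by $E^TS(U)$, we obtain
\begin{equation}\label{pert}
\A^0\pa_\tau V+\A^1\pa_uV+t\A^a\pa_aV+\A^\sharp V=F,\qquad F=-E^{-1}\Res[\Ua].
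\end{equation}
The matrices $\A^0=E^TSE$, $\A^1=E^TSME$ and $\A^a=E^TSA^aE$ are evaluated at $U$ and are symmetric. The matrix $\A^\sharp$ comes from Taylor's formula. At $V=0$ it acts on a vector $V'$ by
\begin{equation}\label{Asharp}
\begin{split}
\A^\sharp V'={}&E^{-1}\big\{(\pa_\tau E+M\pa_uE+tA^a\pa_aE)V'+dM(EV')\pa_u\Ua+t\,dA^a(EV')\pa_a\Ua\big\}\\
&+E^TdS(EV')\Res[\Ua],
\end{split}
\end{equation}
where $d$ is the differential in $U$. For general $V$ it is a linear combination of the same quantities $\pa_\tau E$, $\pa_uE$, $t\pa_aE$, $\pa_u\Ua$, $t\pa_a\Ua$ and $\Res[\Ua]$. The coefficients are smooth functions of $(V,\Ua,\pa_t\phi,\nabla_y\phi,J)$.

\subsection{The linearized operator}
Take $\phi=-tu$ and $\Ua=\Ub(u)$. Freezing the coefficients of \eqref{pert} at $V=0$ gives
\begin{equation}\label{L}
\Lc=\pa_\tau+\Dm(u)\pa_u+tB^a(u)\pa_a+B^\sharp(u).
\end{equation}

\begin{lemma}\label{structure}
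For $0\le u\le1$ the following hold.
\begin{enumerate}
\item[(i)] $\Dm={\rm diag}(0,D)$, where $D$ is positive definite.
\item[(ii)] $B^\sharp_{ww}=1$.
\item[(iii)] $B^a_{ww}=O(u)$, and the vectors $b^a=B^a_{qw}$, $a=2,\dots,d$, are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $M=\lambda(\Ub,e_1)-A^1(\Ub)$, which gives (i). Since $\ell M=0$, formula \eqref{Asharp} gives $B^\sharp_{ww}=\ell\,dA^1(r)r=d_U\lambda\cdot r=1$. For a transverse vector $\eta$, second order perturbation theory gives
\[
\lambda(\Ub,e_1+\eta)=-u+\eta_aB^a_{ww}+\langle D^{-1}\eta_ab^a,\eta_{a'}b^{a'}\rangle+O(|\eta|^3).
\]
Thus (iii) follows from \eqref{normal} and $\mathbf{(H_2)}$.
\end{proof}

\section{Energy methods and the main theorems}\label{sec3}

Throughout, $0<\delta<\frac12$ is fixed, and
\[
N=2d+1,\qquad N_0=N+5,\qquad s=(1+t^2)^{1/2}.
\]
The constants in $\lesssim$ may depend on the system, the background wave, $u^*$ and $\delta$. They never depend on time or on the size of the perturbation.

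\subsection{The main theorems}
We begin with smooth waves. Let $U^\flat_0(x)$ be a smooth function on $\R$ with values in $\mathscr C$ and with bounded derivatives of all orders. Assume that $\lambda_0(x)=\lambda(U_0^\flat(x),e_1)$ is nondecreasing. The formula $U^\flat(t,x+t\lambda_0(x))=U_0^\flat(x)$ defines a global smooth planar rarefaction wave.

\begin{theorem}[Global stability of smooth waves]\label{thmA}
Let $\Y=\T^{d-1}$ or $\R^{d-1}$, and assume that $\lambda_0'>0$ on $[x_*,x^*]$. There are $\eps_0>0$ and $C$ with the following property. Let $W_0\in C_c^\infty(\R\times\Y)$ vanish for $x\ge x^*$, and let $\|W_0\|_{H^N}=\eps\le\eps_0$. Then the solution of \eqref{system} with data $U^\flat_0+W_0$ exists and is smooth in
\[
\big\{t\ge0,\ x\ge x_*+\lambda_0(x_*)t\big\},
\]
and in this region
\[
|U-U^\flat|\le C\eps(1+t)^{-1+\delta},\qquad |\nabla_{x,y}(U-U^\flat)|\le C\eps(1+t)^{-\frac32+\delta}.
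\]
\end{theorem}

For centered waves we take $\Y=\T^{d-1}$. A \emph{front} on $[0,T)$ is a pair $(g,U_0)$ of smooth functions on $[0,T)\times\Y$ such that, with $\nu=(1,-\nabla g)$,
\begin{equation}\label{front}
\pa_tg=\lambda(U_0,\nu),\qquad \ell(U_0,\nu)\big(\pa_tU_0+A^a(U_0)\pa_aU_0\big)=0 .
\end{equation}
Suppose that $U^r$ is a smooth solution ahead of a surface $C_0=\{x=g(t,y)\}$ which is characteristic for $\lambda$. Then $g$ and the trace $U_0$ of $U^r$ form a front. Our assumption is that, for $Z=(s\pa_t)^i\pa_y^k$ and $i+|k|\le N_0$,
\begin{equation}\label{I}
\mathbf{(I)}\qquad s|Z\nabla g|+s^2|Z(U_0-U_+)|+s^3|Z\,\Pi(U_0-U_+)|\le\eps\quad\text{on }[0,T)\times\Y .
\end{equation}
We denote by $\Uh(t,u,y)$ the one-dimensional fan issuing from $U_0(t,y)$ in the direction $\nu(t,y)$. It is defined by $\pa_u\Uh=-r(\Uh,\nu)$ and $\Uh|_{u=0}=U_0$.

\begin{theorem}[Centered waves]\label{thmB}
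There are $\eps_0>0$ and $C$ with the following property. Let $0<T\le\infty$, and let $(g,U_0)$ be a front satisfying $\mathbf{(I)}$ with $\eps\le\eps_0$. Put $\xi=(g(t,y)-x)/t$. Then \eqref{system} has a $C^1$ solution on $\{0<t<T,\ 0\le\xi\le u^*\}$ which equals $U_0$ on $\xi=0$ and satisfies
\begin{align*}
|U-\Ub(\xi)|&\le C\eps(1+t)^{-1+\delta},\\
|t\pa_xU-r(\Ub(\xi),e_1)|+t|\nabla_yU|&\le C\eps(1+t^2\xi)^{-\frac14+\frac\delta2}.
\end{align*}
Moreover $|U-\Uh(t,\xi,y)|\le C\eps t$ for $t\le1$.
\end{theorem}

We call $U$ the \emph{centered wave} behind the front. Together with $U^r$ it forms a continuous, piecewise $C^1$ solution for $t>0$. Its uniqueness is discussed in Remark \ref{unique}.

In the last theorem we prescribe Cauchy data: the state $U^r(0,\cdot)$ and the initial surface $x=g(0,y)$. The former is given on $\R\times\Y$, although only its values ahead of the surface matter. We write $\mathcal H(p)=\lambda(U_+,(1,-p))$.

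\begin{theorem}[Lifespan and focusing]\label{thmC}
Let $R,t_0>0$. There are $c,\eps_0>0$ and an integer $N_1=N_1(d)$ with the following property. Assume that the data are smooth, that $U^r(0)-U_+$ is supported in $|x|\le R$, and that
\[
\|U^r(0)-U_+\|_{H^{N_1}}+\|g(0)\|_{C^{N_1}}\le\eps\le\eps_0 .
\]
\begin{enumerate}
\item[(a)] The state $U^r$, the front and the centered wave behind it exist for $0<t<c/\eps$.
\item[(b)] Assume also that $U^r(t_0,\cdot)=U_+$ ahead of the front. If $g(t_0,\cdot)$ is constant, then the centered wave is global, and Theorem \ref{thmB} holds with $T=\infty$ and a constant $O(\eps)$ in $\mathbf{(I)}$.
\item[(c)] In the situation of {\rm(b)}, suppose that $g(t_0,\cdot)$ is not constant. Let $\eta=\|\nabla g(t_0)\|_{C^{N_0}}$, and let $\kappa$ be the maximum over $\Y$ of the largest eigenvalue of $\mathcal H''(\nabla g)\nabla^2g$ at $t=t_0$. Then $\kappa>0$, and the wave exists for $t<c/\eta$. It breaks down no later than $T_*=t_0+1/\kappa$: if it continues as a $C^1$ solution behind the front for all $t<T_*$, then $\sup_{C_0\cap\{t'=t\}}|\pa_xU|\to\infty$ as $t\uparrow T_*$.
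\end{enumerate}
\end{theorem}

\begin{remark}
Take $U^r\equiv U_+$ and $g(0)=\eps g_0$ with $g_0$ not constant. Then $\eta$ and $\kappa$ are both of order $\eps$, so (a) is sharp. Another example for \eqref{Euler} is a gas at rest under constant pressure, with a small entropy inhomogeneity of compact support. This is a stationary solution, and it acts on the front as a lens. For each such lens, solving the first equation of \eqref{front} backward from a flat front at time $t_0$ gives initial surfaces with a global wave. All other small initial surfaces lead to breakdown.
\end{remark}

\subsection{The weights and the energies}
The domain of the estimates is $\Sigma_t=\{0<u\le u^\dagger(t)\}\times\Y$, where
\[
u^\dagger(t)=1-c_*\int_0^t(1+t'^2)^{-3/4}dt',\qquad \pa_\tau u^\dagger=-c_*ts^{-3/2}.
\]
We fix $c_*>0$ so small that $u^\dagger>(1+u^*)/2$. The norm $\|\cdot\|$ is that of $L^2(\Sigma_t,du\,dy)$. We put
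\[
X=s^2u,\qquad \Lambda=(1+X)^{1/2},\qquad \vartheta=\frac{t\sqrt u}{\Lambda}\in(0,1),\qquad \Gamma={\rm diag}(1,u^{-1/2}I_{n-1}).
\]
Note that $\pa_\tau\log\Lambda=\vartheta^2$ and $0\le u\pa_u\log\Lambda\le\frac12$.

For a multi-index $\alpha=(i,j,k)$, we write $\pa^\alpha=\pa_\tau^i\pa_u^j\pa_y^k$. The multi-indices of $\pa_\tau,\pa_u,\pa_a$ are denoted by $1_0,1_1,1_a$. We define
\[
\theta_\alpha=\Lambda^{-i-j}u^j,\qquad Y^\alpha=\theta_\alpha\pa^\alpha .
\]
Since $\theta_{\alpha+\beta}=\theta_\alpha\theta_\beta$, the operators $Y^\alpha$ obey the Leibniz rule and the chain rule. With a large constant $K$ to be chosen, the weights are
\begin{equation}\label{weights}
m=u^{-\frac32}\Lambda^{1-\delta}e^{-Ku},\qquad \omega_0=m,\qquad \omega_\alpha=m\Lambda\theta_\alpha\quad(\alpha\ne0).
\end{equation}
We write $V_\alpha=(w_\alpha,q_\alpha)=\omega_\alpha\pa^\alpha V$. The energy, the bulk term and the norm of the source are
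\[
\E=\sum_{|\alpha|\le N}\|V_\alpha\|^2,\qquad \F=\sum_{|\alpha|\le N}\|\Gamma V_\alpha\|^2\ge\E,\qquad
\mathcal N=\sum_{|\alpha|\le N}\|\Gamma^{-1}\omega_\alpha\pa^\alpha F\|^2 .
\]

\subsection{The a priori estimate and the bootstrap ansatz}
Let $\Sy$ be the class of smooth functions $H(\tau,u,y,V)$, defined for $0<u\le1$ and small $V$, such that for every $l$
\[
|\pa_V^lH|\lesssim1,\qquad |Y^\alpha\pa_V^lH|\lesssim\Lambda^{-1}\quad(1\le|\alpha|\le N).
\]
This class is stable under products and under composition with smooth functions. It contains the smooth functions of $u\in[0,1]$, and also $\sqrt u$, $\Lambda^{-1}$, $\vartheta$ and $tu/\Lambda$. We consider equations
\begin{equation}\label{E}
\Lc V+\Pc V=F,\qquad \Pc=G^0\pa_\tau+uG^1\pa_u+\Lambda G^a\pa_a+G^\sharp,
\end{equation}
where $G^0,G^1,G^a$ are symmetric. We say that $\Pc$ is \emph{$\eps$-admissible} if the following two conditions hold.
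\begin{itemize}
\item[$\mathbf{(P_1)}$] Each $G$ has the form $G=\eps\,\Gamma H\Gamma+u^{-1}\sum_lV^lH_l$. Here $V^l$ are the components of $V$, the matrices $H$ and $H_l$ belong to $\Sy$, and $H$ is independent of $V$. For $G^0$ we require $H=0$.
\item[$\mathbf{(P_2)}$] On $u=u^\dagger(t)$ we have $\Dm+uG^1|_{V=0}\ge-C\eps ts^{-3/2}$.
\end{itemize}

\begin{remark}\label{nonlin}
Write \eqref{pert} in the form \eqref{E}, and suppose that $\A^0,\A^1,\A^a,u\A^\sharp\in\Sy$. By Taylor's formula, the part of $G$ which depends on $V$ then has the form required in $\mathbf{(P_1)}$. Also $\A^0=I$ at $V=0$. So $\mathbf{(P_1)}$ reduces to checking that, at $V=0$,
\begin{equation}\label{check}
\Gamma^{-1}G\,\Gamma^{-1}\in\eps\Sy\quad\text{for}\quad G=u^{-1}(\A^1-\Dm),\quad t\Lambda^{-1}(\A^a-B^a),\quad \A^\sharp-B^\sharp .
\end{equation}
\end{remark}

\begin{proposition}[A priori energy estimate]\label{main}
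There are $K$, $\eps_1>0$ and $C$ with the following property. Let $\eps,\eps'\le\eps_1$ and $0<t_1<T\le\infty$, and let $\Pc$ be $\eps$-admissible for $t_1\le t<T$. Let $V(t_1)$ and $F$ be smooth, with compact support in $y$, and let them vanish for $u\le u_1$ for some $u_1>0$. Assume that $\E^{1/2}\le\eps't/s$ at $t=t_1$, and that $\mathcal N^{1/2}\le\eps't/s$ for $t_1\le t<T$. Then \eqref{E} has a smooth solution on $\bigcup_{t_1\le t<T}\Sigma_t$, and
\[
\E(t)^{1/2}\le C\eps'\,t/s .
\]
The constants are independent of $t_1$, $T$ and $u_1$.
\end{proposition}

The proof is by continuity. The bootstrap ansatz, with a small constant $\eps_2\gg\eps_1$, is
\begin{equation}\label{B}
\mathbf{(B)}\qquad\E(t)^{1/2}\le\eps_2\,t/s .
\end{equation}

\section{Preparations for the energy estimates}\label{sec4}

\subsection{Sobolev inequalities}

\begin{lemma}\label{Sobolev}
With constants depending on $K$, we have
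\begin{equation}\label{sob}
(um)^{-1}|V_\alpha|\lesssim\Lambda^{\delta-\frac12}\E^{1/2}\quad(|\alpha|\le N-d),\qquad
|V|\lesssim u\Lambda^{\delta-1}\E^{1/2}\le s^{\delta-1}\E^{1/2}.
\end{equation}
In particular,
\begin{equation}\label{sob2}
|\pa_uV|+u^{-1}|\pa_\tau V|+\Lambda u^{-1}|\nabla_yV|\lesssim\Lambda^{\delta-\frac12}\E^{1/2}.
\end{equation}
At a point $(u,y)$, only the part of $\E$ carried by $[u/2,u]\times\Y$ is used.
\end{lemma}

\begin{proof}
By \eqref{weights},
\[
\Lambda^{-1}u|\pa_uV_\alpha|\lesssim|V_\alpha|+|V_{\alpha+1_1}|,\qquad |\pa_aV_\alpha|\le|V_{\alpha+1_a}|.
\]
On the interval $[u-\frac{u}{2\Lambda},u]$ the functions $u$ and $\Lambda$ vary by bounded factors. We apply the Sobolev inequality with one derivative in $u$ on this interval and with $d-1$ derivatives in $y$. It gives $|V_\alpha|\lesssim(\Lambda/u)^{1/2}\E^{1/2}$. Since $(um)^{-1}\lesssim u^{1/2}\Lambda^{\delta-1}$, the first bound follows.

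For $\alpha=0$ we have the stronger inequality $u|\pa_u\pa_y^kV_0|\lesssim|V_{(0,0,k)}|+|V_{(0,1,k)}|$. We may therefore use the interval $[u/2,u]$, and we get $|V_0|\lesssim u^{-1/2}\E^{1/2}$. Together with $\Lambda\ge s\sqrt u$, this gives the second bound. Finally, \eqref{sob2} is the case $|\alpha|=1$ of the first bound.
\end{proof}

\subsection{The order of the derivatives and the commutators}
In this subsection and in Section \ref{sec5}, \emph{all implicit constants are independent of $K$}. The reason is that $e^{-Ku}$ is a common factor of all the weights.

We write $\beta\prec\alpha$ if $\beta$ precedes $\alpha$ in the following lexicographic order. We first compare the lengths. We then compare the numbers $i$ of $\tau$-derivatives. We finally compare the numbers $j$ of $u$-derivatives, which are arranged in the order
\[
1,\ 0,\ 2,\ 3,\ \dots,\ N .
\]

\begin{lemma}\label{commutator}
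Let $R_\alpha=\omega_\alpha[\pa^\alpha,\Lc]V$. Then $|\Gamma^{-1}R_\alpha|\lesssim\sum_{|\beta|\le|\alpha|}|\Gamma V_\beta|$, and
\begin{equation}\label{comm}
|\langle R_\alpha,V_\alpha\rangle|\lesssim|q_\alpha|^2+|\Gamma V_\alpha|\Big(\sum_{\beta\prec\alpha}|\Gamma V_\beta|+\sqrt u\,\vartheta\sum_a|V_{\alpha-1_1+1_a}|\Big).
\end{equation}
The last sum is present only if $j\ge1$.
\end{lemma}

\begin{proof}
We consider the terms in which $i'$ derivatives in $\tau$ and $l$ derivatives in $u$ fall on a coefficient of $\Lc$. Let $\beta$ be the multi-index that remains on $V$.

\emph{The coefficient $\Dm$.} Here $\beta=\alpha-(l-1)1_1\neq0$, and the term is $(u/\Lambda)^{l-1}\Dm^{(l)}V_\beta$. For $l=1$ it equals $(0,D'q_\alpha)$. For $l\ge2$ it is of lower order.

\emph{The coefficient $B^\sharp$.} Here $\beta=\alpha-l1_1$ is of lower order, and $\omega_\alpha/\omega_\beta\le\Lambda(u/\Lambda)^l\le1$.

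\emph{The coefficient $tB^a$.} Here $\beta=\alpha-i'1_0-l1_1+1_a$, and the term is
\[
t\Lambda^{-i'}(u/\Lambda)^l\,(\pa_u^lB^a)V_\beta .
\]
If $l=0$, then $i'\ge1$ and $\beta\prec\alpha$. The scalar factor is at most $u^{-1/2}$, and $u^{-1/2}\Gamma^{-1}B^a\Gamma^{-1}$ is bounded because $B^a_{ww}=O(u)$. If $l\ge1$, the scalar factor is at most $tu/\Lambda=\sqrt u\,\vartheta\le1$. In this case $\beta$ is of lower order unless $(i',l)=(0,1)$. That exception gives the last sum in \eqref{comm}.
\end{proof}

\section{Linear energy estimates}\label{sec5}

In this section $\Lc V=f$, and $V$ is smooth and vanishes near $u=0$. We put
\[
\mathcal Q=\sum_{|\alpha|\le N}\|q_\alpha\|^2,\qquad \mathcal Z=\sum_{|\beta|\le N-1}\|\Gamma^{-1}mY^\beta f\|^2 .
\]

\subsection{The coupling relation}

\begin{lemma}\label{coupling}
For $|\beta|\le N-1$ we have
\begin{align}
\sum_a\|\vartheta w_{\beta+1_a}\|^2&\lesssim\|u^{-1/2}q_{\beta+1_1}\|^2+\mathcal R_\beta,\label{c1}\\
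\|u^{-1/2}q_{\beta+1_1}\|^2&\lesssim\sum_a\|w_{\beta+1_a}\|^2+\mathcal R_\beta,\label{c2}\\
\sum_a\|\sqrt u\,\vartheta V_{\beta+1_a}\|^2&\lesssim\mathcal R_\beta,\label{c3}
\end{align}
where $\mathcal R_\beta=\mathcal Q+\mathcal Z+\sum_{|\beta'|\le|\beta|}\|\Gamma V_{\beta'}\|^2$.
\end{lemma}

\begin{proof}
We multiply the $q$-row of $\Lc\pa^\beta V=\pa^\beta f-[\pa^\beta,\Lc]V$ by $\sqrt u\,m\theta_\beta$. We have
\[
\omega_{\beta+1_0}=m\theta_\beta,\qquad \omega_{\beta+1_1}=um\theta_\beta,\qquad \omega_{\beta+1_a}=\Lambda m\theta_\beta,\qquad m\theta_\beta\le\omega_\beta .
\]
Hence
\begin{equation}\label{relation}
u^{-1/2}Dq_{\beta+1_1}+\vartheta\,b^aw_{\beta+1_a}=\rho_\beta,
\end{equation}
where
\[
|\rho_\beta|\lesssim|q_{\beta+1_0}|+\sum_a|q_{\beta+1_a}|+|V_\beta|+|\Gamma^{-1}R_\beta|+|\Gamma^{-1}mY^\beta f| .
\]
By Lemma \ref{commutator}, $\|\rho_\beta\|^2\lesssim\mathcal R_\beta$. By Lemma \ref{structure}, the vectors $b^a$ are independent and $D$ is invertible. So we can solve \eqref{relation} pointwise either for all the $\vartheta w_{\beta+1_a}$ or for $u^{-1/2}q_{\beta+1_1}$. This gives \eqref{c1} and \eqref{c2}. Multiplying the first solution by $\sqrt u$ gives \eqref{c3}.
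\end{proof}

\subsection{The fundamental energy inequality}

\begin{proposition}\label{linear}
There are positive constants $K$, $c_\alpha$, $c$ and $C$ such that
\begin{equation}\label{lin}
\sum_{|\alpha|\le N}c_\alpha\Big(\frac{d}{d\tau}\|V_\alpha\|^2+\mathcal B_\alpha\Big)+c\F\le2\sum_{|\alpha|\le N}c_\alpha\int_{\Sigma_t}\langle\omega_\alpha\pa^\alpha f,V_\alpha\rangle+C\mathcal Z,
\end{equation}
where $\mathcal B_\alpha=\int_{u=u^\dagger}\langle(\Dm-\pa_\tau u^\dagger)V_\alpha,V_\alpha\rangle dy$.
\end{proposition}

\begin{proof}
We pair the equation for $\pa^\alpha V$ with $2\omega_\alpha^2\pa^\alpha V$ and integrate. The term $tB^a\pa_a$ drops out, and we obtain
\begin{equation}\label{identity}
\frac d{d\tau}\|V_\alpha\|^2+\mathcal B_\alpha+2\int I_\alpha=2\int\langle\omega_\alpha\pa^\alpha f-R_\alpha,V_\alpha\rangle,
\end{equation}
with
\[
I_\alpha=\langle B^\sharp V_\alpha,V_\alpha\rangle-(\pa_\tau\log\omega_\alpha)|V_\alpha|^2-(\pa_u\log\omega_\alpha)\langle Dq_\alpha,q_\alpha\rangle-\tfrac12\langle D'q_\alpha,q_\alpha\rangle .
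\]
By \eqref{weights}, $\omega_\alpha=u^{j-\frac32}\Lambda^{n_\alpha}e^{-Ku}$, where $n_0=1-\delta$ and $n_\alpha=2-\delta-i-j$ for $\alpha\ne0$. Therefore
\[
\pa_\tau\log\omega_\alpha=n_\alpha\vartheta^2,\qquad -\pa_u\log\omega_\alpha=K+\frac{\kappa_\alpha}u,\qquad \kappa_\alpha=\tfrac32-j-n_\alpha\,u\pa_u\log\Lambda .
\]
Since $B^\sharp_{ww}=1$, the coefficient of $w_\alpha^2$ in $I_\alpha$ is $1-n_\alpha\vartheta^2$. It is at least $\delta$, except when $i=j=0$ and $k\neq0$. In that case it is at least $\delta-\vartheta^2$. For $j=0$ we have $\kappa_\alpha\ge\frac12$. For $j=1$ we have $n_\alpha\le1-\delta$, so $\kappa_\alpha\ge\frac\delta2$. For $j\ge2$ we only know that $\kappa_\alpha$ is bounded. After applying Young's inequality to the cross terms of $B^\sharp$, we get
\[
I_\alpha\ge c\big(|\Gamma V_\alpha|^2+K|q_\alpha|^2\big)-C|q_\alpha|^2-C\,\mathbf{err}_\alpha,\qquad
\mathbf{err}_\alpha=\begin{cases}\vartheta^2w_\alpha^2,&i=j=0,\ k\ne0,\\ u^{-1}|q_\alpha|^2,&j\ge2,\\0,&\text{otherwise.}\end{cases}
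\]
In the first case we write $\alpha=\beta+1_a$ and use \eqref{c1}. The index $\beta+1_1$ has the same length as $\alpha$, with $i=0$ and $j=1$. So it precedes $\alpha$.

In the second case we write $\alpha=\beta+1_1$ and use \eqref{c2}. The indices $\beta+1_a$ have the same length and the same $i$ as $\alpha$, and they have $j-1\ge1$ derivatives in $u$. So they also precede $\alpha$.

We bound the commutator in \eqref{identity} by \eqref{comm}, \eqref{c3} and Young's inequality. Altogether,
\begin{align*}
&\frac d{d\tau}\|V_\alpha\|^2+\mathcal B_\alpha+c'\big(\|\Gamma V_\alpha\|^2+K\|q_\alpha\|^2\big)\\
&\qquad\le2\int\langle\omega_\alpha\pa^\alpha f,V_\alpha\rangle+C'\Big(\sum_{\beta\prec\alpha}\|\Gamma V_\beta\|^2+\mathcal Q+\mathcal Z\Big),
\end{align*}
where $c'$ and $C'$ are independent of $K$. We choose $c_\alpha>0$ decreasing so fast along the order $\prec$ that $C'\sum_{\alpha\succ\beta}c_\alpha\le\frac12c'c_\beta$ for every $\beta$. We then choose $K$ so that $c'K\min c_\alpha\ge C'\sum c_\alpha$. Summing the inequalities with the coefficients $c_\alpha$ gives \eqref{lin}.
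\end{proof}

From now on $K$ is fixed.

\section{Nonlinear estimates and closing the bootstrap ansatz}\label{sec6}

We prove Proposition \ref{main}. Write $\Pc=P^\mu\pa_\mu+G^\sharp$, where $\mu$ runs over $0,1,\dots,d$, with $\pa_0=\pa_\tau$ and $\pa_1=\pa_u$. Then $P^\mu=\Lambda\theta_{1_\mu}G^\mu$ (no sum).

\subsection{The lateral boundaries}
Under $\mathbf{(B)}$, Lemma \ref{Sobolev} gives $|G^0|\lesssim\eps_2$ and $|V|\lesssim\eps_2ts^{\delta-2}\le\eps_2ts^{-3/2}$. By $\mathbf{(P_1)}$ and $\mathbf{(P_2)}$, on $u=u^\dagger$ we have
\begin{equation}\label{outflow}
\Dm+P^1-(\pa_\tau u^\dagger)(I+G^0)\ge\big(\tfrac12c_*-C\eps-C\eps_2\big)ts^{-3/2}>0 .
\end{equation}
Thus no characteristic enters through $u=u^\dagger$, and no boundary condition is needed there.

On the surface $u=u_1t_1/t$, the corresponding matrix at $V=0$ is
\[
\Dm+uG^1+u=u\,\Gamma\big({\rm diag}(1,D+u)+\eps H\big)\Gamma>0 .
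\]
By finite speed of propagation, $V$ vanishes for $u\le u_1t_1/t$. So the values of the coefficients near $u=0$ play no role.

We may therefore extend the data and the coefficients to $u\in\R$ and apply the local theory. The solution on $\Sigma_t$ does not depend on the extension. On bounded time intervals, $\E$ controls the $H^N(\Sigma_t)$ norm of $V$. Hence the solution continues as long as $\mathbf{(B)}$ holds, and it suffices to improve $\mathbf{(B)}$.

\subsection{Estimates on the error terms}
Let $G=G_{\rm l}+G_{\rm n}$ be the decomposition in $\mathbf{(P_1)}$. We regard $G_{\rm n}$ as a function of $(\tau,u,y)$ through the solution $V$. Put $|V|_h=\sum_{|\alpha|\le h}|V_\alpha|$, so that
\[
m^{-1}|V|_h=|V|+\Lambda\sum_{1\le|\alpha|\le h}|Y^\alpha V| .
\]
We claim that for $|\alpha|\le N$
\begin{equation}\label{Gbound}
\Lambda^{\min(1,|\alpha|)}\big|\Gamma^{-1}(Y^\alpha G_{\rm l})\Gamma^{-1}\big|\lesssim\eps,\qquad
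\Lambda^{\min(1,|\alpha|)}|Y^\alpha G_{\rm n}|\lesssim(um)^{-1}|V|_{|\alpha|}.
\end{equation}
The first bound follows from the definition of $\Sy$. For the second we expand by the chain rule. If no derivative falls on $V$, then the explicit derivatives provide the factor $\Lambda^{-1}$. Otherwise we keep the factor $Y^\beta V$ of highest order. The other factors have order at most $N/2$, so they are bounded by Lemma \ref{Sobolev}.

We now write
\[
\omega_\alpha\pa^\alpha(\Pc V)=\omega_\alpha P^\mu\pa_\mu\pa^\alpha V+T_\alpha .
\]
The terms of $T_\alpha$ which come from $P^\mu$ have $0\ne\alpha'\le\alpha$ and the form
\[
\omega_\alpha\,\pa^{\alpha'}P^\mu\,\pa^{\alpha-\alpha'+1_\mu}V=\theta_{1_\mu}^{-1}\,Y^{\alpha'}\big(\Lambda\theta_{1_\mu}G^\mu\big)\,V_{\alpha-\alpha'+1_\mu}.
\]
A derivative falling on $\Lambda\theta_{1_\mu}$ provides a factor $\Lambda^{-1}$, and one falling on $G^\mu$ is covered by \eqref{Gbound}. The terms which come from $G^\sharp$ are $(Y^{\alpha'}G^\sharp)V_{\alpha-\alpha'}$, with an extra factor $\Lambda$ only when $\alpha'=\alpha\ne0$. They are also covered by \eqref{Gbound}. For $|\beta|\le N-1$, the terms of $mY^\beta(\Pc V)$ have the same form without the factor $\Lambda$, and now $\alpha'=0$ is allowed. Therefore
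\[
\sum_{|\alpha|\le N}|\Gamma^{-1}T_\alpha|+\sum_{|\beta|\le N-1}|\Gamma^{-1}mY^\beta(\Pc V)|\lesssim\eps\sum_{|\alpha|\le N}|\Gamma V_\alpha|+(um)^{-1}\!\!\sum_{\substack{h+h'\le N+1\\h,h'\le N}}\!\!|V|_h|V|_{h'} .
\]
In each product, one of $h,h'$ is at most $(N+1)/2=N-d$. We apply Lemma \ref{Sobolev} to that factor and use $\delta<\frac12$. With $f=F-\Pc V$, we obtain
\begin{equation}\label{Tbound}
\sum_{|\alpha|\le N}\|\Gamma^{-1}T_\alpha\|^2\lesssim(\eps+\eps_2)^2\F,\qquad \mathcal Z\lesssim\mathcal N+(\eps+\eps_2)^2\F .
\end{equation}

For the top order term, the symmetry of $P^\mu$ gives
\begin{align*}
2\int\langle\omega_\alpha P^\mu\pa_\mu\pa^\alpha V,V_\alpha\rangle={}&\frac d{d\tau}\int\langle G^0V_\alpha,V_\alpha\rangle+\int_{u=u^\dagger}\langle(P^1-\pa_\tau u^\dagger G^0)V_\alpha,V_\alpha\rangle dy\\
&-\int\big\langle\omega_\alpha^{-2}\pa_\mu(\omega_\alpha^2P^\mu)V_\alpha,V_\alpha\big\rangle .
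\end{align*}
The logarithmic derivatives of $\omega_\alpha$ along $\pa_\tau$ and $u\pa_u$ are bounded. So by \eqref{Gbound} and Lemma \ref{Sobolev}, the last integral is $O((\eps+\eps_2)\F)$.

\subsection{Conclusion}
We insert $f=F-\Pc V$ in \eqref{lin}. The boundary terms add up to a nonnegative quantity by \eqref{outflow}. The modified energy
\[
\widetilde\E=\sum c_\alpha\int\langle(I+G^0)V_\alpha,V_\alpha\rangle
\]
is equivalent to $\E$, and it satisfies
\[
\frac{d\widetilde\E}{d\tau}+c\F\le C(\eps+\eps_2)\F+C\mathcal N^{1/2}\F^{1/2}+C\mathcal N .
\]
We fix $\eps_2$ small and use $\F\ge\E$. This gives
\[
\frac{d\widetilde\E}{d\tau}+c''\widetilde\E\le C\eps'^2t^2/s^2
\]
with $c''>0$. Since $t/s$ is increasing, $\E^{1/2}\le C\eps't/s$. For $\eps_1$ small this improves $\mathbf{(B)}$, and Proposition \ref{main} follows. \qed

\section{Global stability of smooth rarefaction waves}\label{sec7}

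We prove Theorem \ref{thmA}. Choose $x_-<x_*$ and $x_+>x^*$ so that $\lambda_0'>0$ on $[x_-,x_+]$. We translate so that $x_+=0$, and take $U_+=U_0^\flat(0)$. We normalize as in Section \ref{sec2}, with $\lambda_0(x_-)=-1$ and $u^*=-\lambda_0(x_*)$. Define $h$ on $[0,1]$ by $\lambda_0(-h(u))=-u$, and let $u_1=-\lambda_0(x^*)>0$.

In the coordinates given by $\phi=-tu-h(u)$, the wave $U^\flat$ is exactly $\Ub(u)$. We take $\Ua=\Ub$, so that $F=0$ and $J=1+h'(u)/t$. At $V=0$ we have
\[
\A^1=J^{-1}\Dm,\qquad \A^a=B^a,\qquad \A^\sharp=J^{-1}B^\sharp .
\]
For $t\ge t_1\ge1$ we have $J^{-1}-1\in t_1^{-1}\Sy$. Also $\Gamma^{-1}\Dm\Gamma^{-1}=u\Dm$. So \eqref{check} holds with $t_1^{-1}$ in the place of $\eps$. Condition $\mathbf{(P_2)}$ holds because $J^{-1}\Dm\ge0$. We fix $t_1$ with $t_1^{-1}\le\eps_1$.

For small $\eps$, the local theory gives a smooth solution on $[0,t_1]\times\R\times\Y$. All spacetime derivatives of $U-U^\flat$ of order at most $N$ are $O(\eps)$ in $L^2$. The plane $u=u_1$ is a characteristic surface of $U^\flat$ for the fastest speed. So $U=U^\flat$ ahead of it, as long as the solution exists. In particular $V(t_1)$ vanishes for $u\le u_1$, and $\E(t_1)\lesssim\eps^2$.

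Proposition \ref{main} with $T=\infty$ continues the solution to $\{t\ge t_1,\ u\le u^\dagger(t)\}$, with $\E\lesssim\eps^2$. This region contains $\{t\ge t_1,\ u\le u^*\}$. On the support of $V$ we have $\Lambda\gtrsim t$, and $\pa_x=-(tJ)^{-1}\pa_u$. The decay estimates now follow from \eqref{sob} and \eqref{sob2}. \qed

\section{Construction of centered rarefaction waves}\label{sec8}

We prove Theorem \ref{thmB}.

\subsection{The layer and the coordinates}
The \emph{layer} is the set $\{0\le u\le1,\ X\le3\}$. It contains the whole fan for $t\le1$. Let $\Oc$ be the class of functions on the layer whose derivatives $\pa_\tau^i(s^{-2}\pa_u)^j\pa_y^k$ are uniformly bounded. We start from $N_0$ derivatives and use up at most five, so at least $N$ remain. We shall use the following facts.
\begin{itemize}
\item The functions $X$, $1/s$ and $t/s$ belong to $\Oc$, and $\pa_u\Oc\subset s^2\Oc$.
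\item If $f\in\Oc$ vanishes to order $j$ at $u=0$, then $f\in X^j\Oc$.
\item If $f\in\Oc$ extends smoothly by zero outside the layer, then $f$ and $X^{1/2}f$ belong to $\Sy$.
\end{itemize}
By $\mathbf{(I)}$, we have $\nabla g\in\eps s^{-1}\Oc$, $U_0-U_+\in\eps s^{-2}\Oc$ and $\Pi(U_0-U_+)\in\eps s^{-3}\Oc$. Applying $\pa_\tau=(t/s)s\pa_t$ to these functions gains a factor $t/s$.

By \eqref{front} and \eqref{normal}, $\pa_tg\in\eps s^{-2}\Oc$. We translate in $x$ so that $g(t,0)\to0$ as $t\uparrow T$. Then $g\in\eps s^{-1}\Oc$.

Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,2]$ and supported in $[0,3)$. We take
\[
\phi=\chi(X)g(t,y)-tu .
\]
On the support of $\chi'(X)$ we have $t\ge1$. Hence
\begin{equation}\label{phi}
J-1\in\eps\Oc,\qquad \nabla_y\phi\in\eps s^{-1}\Oc,\qquad \pa_t\phi+u\in\eps s^{-2}\Oc,
\end{equation}
and these three functions vanish outside the layer.

\subsection{The approximate solution}
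Let $r_0$ and $\ell_0$ be the eigenvectors at $(U_0,\nu)$, and put $M_0=\pa_tg-A(U_0,\nu)$. We take
\begin{equation}\label{Uap}
\Ua=\Ub+W,\qquad W=\chi(X)\big(\Uh-\Ub+u(Q-\varrho r_0)\big).
\end{equation}
The vector $Q(t,y)\in\ker\ell_0$ and the scalar $\varrho(t,y)$ will be chosen so that $\Res=\Res[\Ua]$ satisfies
\begin{equation}\label{jets}
\Res=0\quad\text{and}\quad\ell_0\pa_u\Res=0\qquad\text{on }u=0 .
\end{equation}
On $u=0$ we have $\pa_u\Ua=Q-(1+\varrho)r_0$. The first condition reads
\[
M_0Q=-\big(\pa_\tau U_0+tA^a(U_0)\pa_aU_0\big).
\]
By \eqref{front} it has a unique solution in $\ker\ell_0$, and $Q\in\eps ts^{-2}\Oc$.

For the second condition, we differentiate \eqref{selfsim} in $u$. We use $\ell_0M_0=0$, $\ell_0Q=0$ and $\ell_0\,dA(r_0)r_0=1$, where $dA$ is taken at $(U_0,\nu)$. The result is the Riccati equation
\begin{equation}\label{Riccati}
(\pa_\tau+t\lambda^a\pa_a)\varrho+\varrho=-\varrho^2+c_1(1+\varrho)+c_0,\qquad \lambda^a=\ell_0A^a(U_0)r_0,
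\end{equation}
with
\begin{align*}
c_1&=\ell_0\big\{-(\pa_\tau+tA^a\pa_a)r_0-t\,dA^a(r_0)\pa_aU_0+dA(Q)r_0+dA(r_0)Q\big\},\\
c_0&=\ell_0\big\{(\pa_\tau+tA^a\pa_a)Q+t\,dA^a(Q)\pa_aU_0-dA(Q)Q\big\}.
\end{align*}
By $\mathbf{(I)}$ and \eqref{normal}, the functions $t\lambda^a$, $c_0$ and $c_1$ belong to $\eps ts^{-1}\Oc$.

We solve \eqref{Riccati} with $\varrho=0$ at an early time $\tau_1$. We differentiate in $y$ and integrate along the characteristics. For $k\le N_0-2$, and as long as $\|\varrho\|_{C^k}$ is small, this gives
\[
\frac d{d\tau}\|\varrho\|_{C^k}+\tfrac12\|\varrho\|_{C^k}\le C\eps t/s .
\]
Hence $\|\varrho\|_{C^k}\lesssim\eps t/s$, and the $\tau$-derivatives are estimated from the equation. Each higher $y$-derivative solves a linear equation whose damping is $1+O(t)$ as $t\to0$. It is therefore bounded on every half-line $\tau\le\tau_2<\log T$, uniformly in $\tau_1$. Letting $\tau_1\to-\infty$ along a sequence, we obtain a smooth solution $\varrho\in\eps ts^{-1}\Oc$.

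\begin{lemma}\label{source}
The source $F=-E^{-1}\Res$ vanishes outside the layer, and $\mathcal N^{1/2}\lesssim\eps t/s$.
\end{lemma}

\begin{proof}
By smooth dependence of integral curves on parameters, $\Uh-\Ub\in U_0-U_++\eps us^{-1}\Oc$. Since $u=s^{-2}X$, formula \eqref{Uap} gives
\begin{equation}\label{W}
W\in\eps s^{-2}\Oc,\qquad \Pi W\in\eps s^{-3}\Oc .
\end{equation}
We write $\Res=\pa_\tau W+tA^a(\Ua)\pa_aW+M\pa_uW+M\Ub'$. We use \eqref{phi}, \eqref{W}, the identity $(u+A^1(\Ub))\Ub'=0$, and the fact that $\Ua-U_+$ and $\Ub'+r_+$ belong to $s^{-2}\Oc$. Modulo $\eps s^{-2}\Oc$, we then have $\pa_\tau W\equiv0$ and
\begin{align*}
tA^a(\Ua)\pa_aW&\equiv t(\ell_+\pa_aW)A^a(U_+)r_+,\\
JM\pa_uW&\equiv-A^1(U_+)\Pi\pa_uW+(\pa_a\phi)(\ell_+\pa_uW)A^a(U_+)r_+,\\
JM\Ub'&\equiv-(\pa_a\phi)A^a(U_+)r_+ .
\end{align*}
The right-hand sides belong to $\eps s^{-1}\Oc$, and $\ell_+$ annihilates them by \eqref{normal}. Thus $\Res\in\eps s^{-1}\Oc$ and $\ell_+\Res\in\eps s^{-2}\Oc$.

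For $t\le1$ we gain a factor $t$. Indeed, there $\chi=1$ and $\lambda(\Uh,\nu)=\pa_tg-u=\pa_t\phi$. So
\[
\Res[\Uh]=\pa_\tau\Uh+tA^a(\Uh)\pa_a\Uh\in\eps t\Oc,\qquad \Ua-\Uh\in\eps t\Oc .
\]

In the layer, the first row of $E^{-1}$ is a constant multiple of $\ell_+$ modulo $s^{-1}\Oc$. It follows that $F_q\in\eps ts^{-2}\Oc$ and $F_w\in\eps ts^{-3}\Oc$. By \eqref{jets}, $F_q$ vanishes to first order and $F_w$ to second order at $u=0$. Hence
\[
F_q\in\eps ts^{-2}X\Oc,\qquad F_w\in\eps ts^{-3}X^2\Oc .
\]
In the layer $\omega_\alpha\lesssim u^{j-3/2}$, so $|\Gamma^{-1}\omega_\alpha\pa^\alpha F|\lesssim\eps t$. The layer has width at most $3s^{-2}$, and the lemma follows.
\end{proof}

\subsection{The equation for the remainder}

\begin{lemma}\label{admissible}
Equation \eqref{pert} has the form \eqref{E} with an $\eps$-admissible $\Pc$.
\end{lemma}

\begin{proof}
By \eqref{phi} and \eqref{W}, the functions $\Ua$, $\pa_t\phi$, $\nabla_y\phi$ and $J$ belong to $\Sy$. Moreover
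\begin{equation}\label{Ediff}
E-E(\Ub,e_1)\in\eps s^{-1}\Oc .
\end{equation}
So Remark \ref{nonlin} applies. It remains to check \eqref{check} and $\mathbf{(P_2)}$ at $V=0$. All the differences in \eqref{check} vanish outside the layer.

\emph{The coefficient $\A^1$.} It is block diagonal, and its $qq$-block is $D+\eps\Oc$. Its $ww$-entry is $J^{-1}\mu$, where $\mu=\pa_t\phi-\lambda(\Ua,\nu_\phi)$. Since $\pa_{\omega_a}\lambda(\Ub,e_1)=O(u)$, we have $\mu\in\eps s^{-2}\Oc$. The front is characteristic, so $\mu=0$ at $u=0$. Therefore $\mu\in\eps u\Oc$, and \eqref{check} holds for $\A^1$.

For $t\le1$ we have $\mu=\lambda(\Uh,\nu)-\lambda(\Ua,\nu)=O(\eps t)$. The boundary $u=u^\dagger$ meets the layer only for bounded $t$. This proves $\mathbf{(P_2)}$.

\emph{The coefficient $\A^a$.} By \eqref{W} and \eqref{Ediff}, $t(\A^a-B^a)\in\eps\Oc$.

\emph{The coefficient $\A^\sharp$.} We use \eqref{Asharp}. The functions $\pa_\tau E$, $t\pa_aE$, $t\pa_a\Ua$, $\pa_uW$ and $\Res$ belong to $\eps\Oc$. So every term differs from its planar value by $\eps\Oc$, except possibly
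\[
E^{-1}M\pa_uE=\A^1E^{-1}\pa_uE .
\]
By \eqref{Ediff}, $E^{-1}\pa_uE$ differs from its planar value by $\eps s\Oc$. The $w$-row of the product carries the factor $\mu$. It thus belongs to $\eps us\Oc\subset\eps\Oc$, and its planar value is zero. The $q$-row differs from its planar value by $\eps s\Oc$. In \eqref{check} this row is multiplied by $\sqrt u$, and $s\sqrt u=X^{1/2}$. This proves \eqref{check} for $\A^\sharp$.
\end{proof}

\subsection{Passage to the limit}
Let $\zeta$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large integers $h$, we replace the right-hand side of \eqref{pert} by $\zeta(hu)\zeta(ht)F$, and we take zero data at $t_1=1/(2h)$. The cutoffs have bounded $Y^\alpha$-derivatives, uniformly in $h$. So Lemmas \ref{source} and \ref{admissible} allow us to apply Proposition \ref{main}. We obtain solutions on $[t_1,T)$ with $\E^{1/2}\lesssim\eps t/s$.

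By Lemma \ref{Sobolev}, these solutions are bounded in $C^{d+1}_{\rm loc}$ on $\{t>0,\ u>0\}$. A subsequence converges in $C^d_{\rm loc}$ to a solution $V$ of \eqref{pert}. The limit satisfies \eqref{sob} and \eqref{sob2} with $\eps t/s$ in the place of $\E^{1/2}$. By lower semicontinuity, the weighted $L^2$ bounds on its spatial derivatives also hold at each time.

The limit is $C^1$ up to $u=0$. Indeed, $V$, $\pa_\tau V$ and $\nabla_yV$ are $O(u)$. By the last assertion of Lemma \ref{Sobolev}, $\pa_uV\to0$ as $u\to0$ for each $t$, uniformly in $y$. This convergence is locally uniform in $t$, because $\pa_\tau\pa_uV$ is bounded on compact time intervals by \eqref{sob}.

Hence $U=\Ua+EV$ is a $C^1$ solution which equals $U_0$ on the front. We have
\[
\xi=u+(1-\chi(X))g/t=u+O(\eps s^{-2}),
\]
and $\xi=u$ for $X\le2$. So the domain contains $\{0\le\xi\le u^*\}$, and $\Lambda^2$ is comparable to $1+t^2\xi$. The Cartesian derivatives are
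\[
t\pa_x=-J^{-1}\pa_u,\qquad t\pa_a|_x=t\pa_a+J^{-1}(\pa_a\phi)\pa_u .
\]
The estimates of Theorem \ref{thmB} now follow from \eqref{sob}, \eqref{sob2}, \eqref{phi}, \eqref{W} and \eqref{Ediff}. For the last one we also use $\Ua-\Uh=O(\eps t)$. \qed

\begin{remark}[Uniqueness]\label{unique}
Let $U'$ be another $C^1$ solution on $\{0\le u\le u^\dagger(t)\}$ which equals $U_0$ on the front. Assume that $|U'-\Ub|+|\pa_u(U'-\Ub)|+t|\nabla_yU'|$ is less than a small fixed constant for $t$ near $0$. Then $U'=U$.

To see this, note that $V'=E^{-1}(U'-U)$ solves a homogeneous linear system. Its principal part is that of \eqref{pert} along $U$. For small $t$, its zeroth order coefficient is close to $B^\sharp$. We use the energy identity with the weight $e^{-Ku}$ alone, with $K$ large. By Lemma \ref{structure} and \eqref{outflow}, it gives $\|V'(t)\|\lesssim(t'/t)^{1/2}\|V'(t')\|$ for small $t'<t$. Letting $t'\to0$ shows that $V'=0$ for small $t$. Gronwall's inequality extends this to all $t$.
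\end{remark}

\section{The leading front: lifespan and focusing}\label{sec9}

We prove Theorem \ref{thmC}. Let $h$ be a large integer depending only on $d$, and take $N_1=3h+d+2$. Put $T=c/\eps$. For small $c$, the standard energy estimate shows that $U^r$ exists on $[0,T]$, with
\begin{equation}\label{Ur}
\|\pa^\alpha(U^r-U_+)\|_{L^2}\lesssim\eps\quad(|\alpha|\le N_1),\qquad |\pa^\alpha(U^r-U_+)|\lesssim\eps\quad(|\alpha|\le N_1-d).
\end{equation}
In this section $\pa^\alpha$ denotes derivatives in $(t,x,y)$. By \eqref{normal}, $U^r=U_+$ for $x\ge R$. The implicit constants may depend on $R$ and $t_0$, but not on $c$ once $c$ is small.

\subsection{Decay ahead of the front}
Let $W=\nabla_yU^r$. For $|\alpha|\le3h$, we have
\begin{equation}\label{Weq}
\big|(\pa_t+A^1(U^r)\pa_x+A^a(U^r)\pa_a)\pa^\alpha W\big|\lesssim\eps\sum_{|\beta|\le|\alpha|}|\pa^\beta W| .
\end{equation}
For $k\le3h$, put $\mathsf e_k=\sum_{|\alpha|\le k}\int e^x\langle S(U^r)\pa^\alpha W,\pa^\alpha W\rangle\,dx\,dy$. The matrix $SA^1(U_+)$ is nonpositive, with kernel $\R r_+$. Hence
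\[
\dot{\mathsf e}_k+c'\sum_{|\alpha|\le k}\int e^x|\Pi\pa^\alpha W|^2\le C\eps\,\mathsf e_k .
\]
Apply $\Pi$ to the expression in \eqref{Weq} for $|\alpha|\le k-1$. The vectors $\Pi A^a(U_+)r_+$ are independent by Lemma \ref{structure}. So
\[
|\nabla_y\pa^\alpha W|\lesssim\sum_{|\beta|\le k}\big(|\Pi\pa^\beta W|+\eps|\pa^\beta W|\big).
\]
Since $W$ has mean zero in $y$, the Poincar\'e inequality gives $\dot{\mathsf e}_k+c''\mathsf e_{k-1}\le C\eps\,\mathsf e_k$. The functions $\tilde{\mathsf e}_k=e^{-C\eps t}\mathsf e_k$ are therefore nonincreasing, and $\tilde{\mathsf e}_{k-1}(t)\lesssim t^{-1}\tilde{\mathsf e}_k(t/2)$. Iterating $2h$ times, we get $\mathsf e_h\lesssim\eps^2s^{-2h}$ on $[0,T]$.

Near $U_+$ we take coordinates $(\mathsf w,\mathsf q)$ in the state space. Here $\mathsf w=\lambda(U,e_1)$, and $\mathsf q$ consists of $n-1$ independent first integrals of $r(\cdot,e_1)$ which vanish at $U_+$. The system becomes
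\begin{equation}\label{Riem}
\pa_t\mathsf w+\mathsf w\pa_x\mathsf w=O(\pa_x\mathsf q)+O(W),\qquad \pa_t\mathsf q+\widehat A(U^r)\pa_x\mathsf q=O(W).
\end{equation}
The $O$-terms are linear in their arguments, with coefficients that are smooth in $U^r$. The matrix $\widehat A$ is the map induced by $A^1$ on the quotient by $r$. It is symmetrizable and has negative eigenvalues. So the energy of $\mathsf q$ of order $h$, with the weight $e^x$, satisfies $\dot{\mathsf e}+c'\mathsf e\lesssim\mathsf e_h$. By the Sobolev inequality,
\begin{equation}\label{negl}
|\pa^\alpha W|+|\pa^\alpha\mathsf q|\lesssim\eps s^{-h}\qquad\text{for }x\ge-1,\ t\le T,\ |\alpha|\le h-d .
\end{equation}

\subsection{Proof of (a)}
Let $g$ solve $\pa_tg=\lambda(U^r(t,g,y),(1,-\nabla g))$. We put $p=\nabla g$ and $z_j=(\pa_x^j\mathsf w)(t,g,y)$. We write $\equiv$ for equality up to terms which contain a factor estimated in \eqref{negl}. As long as $|g|\le1$, such terms are $O(\eps s^{-h})$. By \eqref{Riem},
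\begin{equation}\label{frontsys}
\begin{gathered}
\pa_tp+\lambda^a\pa_ap\equiv(\pa_{\mathsf w}\lambda)z_1p,\qquad \nabla z_j\equiv z_{j+1}p,\\
\pa_tz_j\equiv(\pa_tg-z_0)z_{j+1}-\sum_{l=1}^j\binom jlz_lz_{j+1-l}.
\end{gathered}
\end{equation}
By \eqref{normal}, and up to the same kind of terms, $\lambda^a=\pa_{\omega_a}\lambda$ is a smooth function of $(p,z_0)$ which vanishes at the origin. Likewise $\pa_tg-z_0=\lambda(U_0,\nu)-\lambda(U_0,e_1)$ vanishes there to second order.

By \eqref{Ur}, $z_j=O(\eps)$. Differentiating the first equation in $y$ gives, for $k\le N_0+2$,
\[
\frac d{dt}\|p\|_{C^k}\lesssim(\eps+\|p\|_{C^k})\|p\|_{C^k}+\eps s^{-h}.
\]
For small $c$, the front therefore exists on $[0,T]$, with $\|p\|_{C^k}\lesssim\eps$ and $|g|\le1$.

Up to the terms just described, \eqref{frontsys} expresses $\pa_tp$, $\pa_tz_j$ and $\nabla z_j$ as functions which are at least quadratic in $p$, $\nabla p$ and the $z_l$. It expresses $\pa_tz_0$ as a function which is at least cubic. By induction on $i$ we obtain, for $i+|k|\le N_0$,
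\begin{gather*}
|\pa_t^i\pa_y^kp|\lesssim\eps^{1+i}+\eps s^{-h},\qquad |\pa_t^i\pa_y^k\nabla z_0|\lesssim\eps^{2+i}+\eps s^{-h},\\
|\pa_t^i\pa_y^k\pa_tz_0|\lesssim\eps^{3+i}+\eps s^{-h}.
\end{gather*}
Let $z_*=z_0(T,0)$, and let $U_*$ be the state with $(\mathsf w,\mathsf q)=(z_*,0)$. It lies on the rarefaction curve through $U_+$, at a distance $O(\eps)$. We may assume $\eps\le c$, so that $\eps s\le2c$ on $[0,T]$. Integrating back from $T$, we get, for $Z$ as in $\mathbf{(I)}$,
\[
|Zp|\lesssim\eps,\qquad |Z(z_0-z_*)|\lesssim\eps^2+\eps s^{-3},\qquad |Z\,\mathsf q(U_0)|\lesssim\eps s^{-3}.
\]
Moreover
\[
U_0-U_*=(z_0-z_*)\,r(U_*,e_1)+O\big((z_0-z_*)^2+|\mathsf q(U_0)|\big).
\]
So the left-hand side of $\mathbf{(I)}$, formed with $U_*$ in the place of $U_+$, is $O(\eps s+\eps^2s^2+\eps^4s^3)=O(c)$.

The normalization \eqref{normal} at $U_*$ requires a change of frame with velocity $O(\eps)$. This adds $O(\eps s)\pa_y$ to $s\pa_t$, and so preserves the bound. The constants in Theorem \ref{thmB} are uniform for $U_*$ near $U_+$. For small $c$ that theorem applies, and (a) follows.

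\subsection{Proof of (b) and (c)}
For $t\le t_0$, condition $\mathbf{(I)}$ holds with a constant $O(\eps)$ by the preceding estimates. For $t\ge t_0$, the state ahead of the front remains equal to $U_+$, and $\pa_tg=\mathcal H(\nabla g)$. Here $\mathcal H(0)=0$ and $\mathcal H'(0)=0$. If $g(t_0)$ is constant, then $g$ remains constant. Theorem \ref{thmB} then applies with $T=\infty$, which proves (b).

Otherwise, $\|\nabla g\|_{C^{N_0}}\lesssim\eta$ for $t_0\le t<c/\eta$, and each $t$-derivative gains a factor $\eta$. So $\mathbf{(I)}$ holds on $[0,c/\eta)$ with a constant $O(\eps+c)$. This gives the lower bound in (c).

For the upper bound we use the classical transport equation for a weak discontinuity \cite{VC}, which we derive for $C^1$ solutions. The front is ruled by the straight rays
\[
y=y_0-(t-t_0)\mathcal H'(\nabla g(t_0,y_0)),
\]
along which $\nabla g$ is constant. Their Jacobian is
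\[
\mathcal J=\det\big(I-(t-t_0)\mathcal H''\,\nabla^2g(t_0,y_0)\big).
\]
By $\mathbf{(H_2)}$, the matrix $\mathcal H''$ is positive definite. A nonconstant function on the torus is not concave, so $\kappa>0$. The front is smooth for $t<T_*$. Along some ray, $\mathcal J\sim C(T_*-t)^l$ as $t\uparrow T_*$, with an integer $l\ge1$ and $C>0$.

Suppose that the wave is $C^1$ behind the front for $t<T_*$. With $z=x-g$, the system reads
\[
\pa_tU+A^a(U)\pa_aU+(A(U,\nu)-\pa_tg)\pa_zU=0 .
\]
Put $S=S(U_+)$, and let $e$ be the positive multiple of $r(U_+,\nu)$ with $e^TSe=1$. Since $U=U_+$ on $z=0$, we have $\pa_zU=\sigma e$ there, for a continuous function $\sigma$. We multiply the system by $z^{-1}e^TS$ and let $z\uparrow0$. The row $e^TS$ annihilates $A(U_+,\nu)-\pa_tg$, and $\pa_aU\to0$. So in the sense of distributions
\[
e^TS\big(\pa_t+A^a(U_+)\pa_a\big)(\sigma e)+\sigma^2\,d_U\lambda\cdot e=0 .
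\]
The matrices $S$ and $SA^a(U_+)$ are constant and symmetric, and $\lambda^a=e^TSA^a(U_+)e$ is the velocity of the rays. Hence the first term equals $\dot\sigma+\frac12(\pa_a\lambda^a)\sigma$. Here the dot is the derivative along the rays, and $\pa_a\lambda^a=\dot{\mathcal J}/\mathcal J$. The factor $d_U\lambda\cdot e$ is constant along each ray. So $k=\sigma\,d_U\lambda\cdot e$ satisfies
\[
\dot k+\frac{\dot{\mathcal J}}{2\mathcal J}k+k^2=0,\qquad\text{that is,}\qquad
k(t)=\frac{\mathcal J(t)^{-1/2}}{k(t_0)^{-1}+\int_{t_0}^t\mathcal J^{-1/2}dt'} .
\]
By Theorem \ref{thmB}, $k(t_0)>0$. Along the ray chosen above, $k$ is therefore comparable to
\[
(T_*-t)^{-1/2}\ \ (l=1),\qquad \frac1{(T_*-t)|\log(T_*-t)|}\ \ (l=2),\qquad (T_*-t)^{-1}\ \ (l\ge3).
\]
In each case $k\to\infty$. This proves (c) and completes the proof of Theorem \ref{thmC}. \qed

\end{document}
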